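\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\T{\mathbb T}\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\d{\mathrm d}\def\e{\mathrm e}\def\L{\mathscr L}\def\O{\mathscr O}
\def\Q{\mathscr Q}\def\nn{\nabla}\def\pp{\partial}\def\vv{\varepsilon}
\def\<{\langle}\def\>{\rangle}\def\div{\operatorname{div}}
\allowdisplaybreaks

\title{\bf Brownian SQG Vortices of Both Signs and Their Mean-Field Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By means of two-body correctors for the singular drift, the viscous generalized SQG equation on the torus is derived from Brownian point vortices of both signs, without cutoff and for all times. The result covers every kernel of order $|x|^{-1-s}$, $0<s<2$, with suitably chosen independent initial positions when $s>1$. The densities $f_\pm$ of the two species obey the expected McKean--Vlasov system only for $s<1$. For the SQG kernel $s=1$, their equations contain the additional term $-\sqrt2\,\pi(-\Delta)^{1/2}(f_+f_-)$. For $s>1$, the product $f_+f_-$ instantly becomes constant in space.
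\end{abstract}

\noindent{\bf AMS subject Classification:} 60K35, 60H10, 35Q35.\\
{\bf Keywords:} Point vortices, SQG equation, singular drift, propagation of chaos.

\section{Introduction}

The approximation of a viscous fluid by Brownian point vortices goes back to Chorin \cite{Ch}. For the Biot--Savart kernel without cutoff, it was justified by Osada \cite{Os2} at large viscosity, and by Fournier, Hauray and Mischler \cite{FHM} at every viscosity for intensities of both signs. Quantitative versions are given in \cite{JW,Wy,FW}.

The generalized surface quasi-geostrophic (SQG) equations have more singular kernels, namely $K(z)\sim z^\perp|z|^{-2-s}$ with $0<s<2$. The SQG equation itself is the case $s=1$, and Biot--Savart corresponds to $s=0$. Take $N$ positive and $N$ negative vortices on $\T=\R^2/\mathbb Z^2$, driven by independent Brownian motions:
\begin{equation}\label{E0}
\begin{cases}
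\d x_i=\frac1N\big\{\sum_{k\ne i}K(x_i-x_k)-\sum_{l}K(x_i-y_l)\big\}\d t+\sqrt{2\nu}\,\d B^i_t,\\[1mm]
\d y_j=\frac1N\big\{\sum_{k}K(y_j-x_k)-\sum_{l\ne j}K(y_j-y_l)\big\}\d t+\sqrt{2\nu}\,\d B^{N+j}_t.
\end{cases}
\end{equation}
The mean-field problem asks whether $\frac1N\sum_i\delta_{x_i}-\frac1N\sum_j\delta_{y_j}$ converges to the solution of
\begin{equation}\label{SQG}
\pp_t\theta+u\cdot\nn\theta=\nu\Delta\theta,\qquad u=K*\theta,
\end{equation}
and whether the two species follow the McKean--Vlasov system
\begin{equation}\label{MV}
\pp_tf_\pm+u\cdot\nn f_\pm=\nu\Delta f_\pm,\qquad\theta=f_+-f_-.
\end{equation}

For deterministic vortices of one sign, the modulated energy method covers all $s<2$, see \cite{Se,NRS}. With both signs that energy is unbounded below. The method of \cite{NS} needs no sign condition, but for super-Coulomb kernels it concerns deterministic systems on time intervals shrinking with $N$. The closest result is due to Wang, Zhao and Zhu \cite{WZZ}. They show, in the whole space and for signed weights, that limit points solve the expected equations for a class of locally integrable kernels which contains the case $s<1$. For $s\ge1$ the kernel is not locally integrable, and to our knowledge the problem has remained open.

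We treat the whole range $0<s<2$. The limit \eqref{SQG} is obtained for every $s$, whereas for $s\ge1$ the limit \eqref{MV} is false for all smooth positive initial densities other than the uniform ones. The heuristic reason is as follows. Two opposite vortices at distance $r$ travel together at speed $r^{-1-s}/N$ and keep their direction for a time of order $r^2$, so they make steps of length $r^{1-s}/N$. Since planar Brownian motion is neighbourhood recurrent, each vortex finds a partner at distance $\e^{-N}$ in a time of order one. These encounters move it by a negligible distance for $s<1$, by a macroscopic distance for $s=1$, and many times around the torus for $s>1$. A different failure of the mean-field limit, caused by dipoles placed in the initial data of a gradient system, is found in \cite{GMPS}.

As in Zvonkin's method \cite{Zv}, we remove the singular drift by solving an auxiliary equation, here a degenerate equation for a single dipole. This is combined with the Fisher information estimate of \cite{FHM}, Yau's relative entropy method \cite{Ya}, and a replacement argument in the spirit of \cite{GPV}. Pair correctors at exponentially small scales have been used for the planar Bose gas \cite{LY} and for coagulating Brownian particles \cite{HR}.

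Section 2 proves well-posedness and a priori estimates for arbitrary intensities. Section 3 applies them to \eqref{E0}; the main result is Theorem \ref{T3.1}.

\section{General results}

Fix $\nu>0$ and $s\in(0,2)$. Let $|z|$ be the distance from $z\in\T$ to $0$, and put $z^\perp=(-z_2,z_1)$, $\nn^\perp=(-\pp_2,\pp_1)$ and $\Lambda=(-\Delta)^{1/2}$. The kernel is subject to the following condition.
\begin{enumerate}
\item[$(H)$] $K=-\nn^\perp G$, where $G$ is even and smooth on $\T\setminus\{0\}$, and $G(z)-s^{-1}|z|^{-s}$ is smooth near $0$.
\end{enumerate}
A multiple of the Green function of $\Lambda^{2-s}$ satisfies $(H)$. Near $0$ we have $K=K_0+O(|z|)$ with $K_0(z):=z^\perp|z|^{-2-s}$. Integrals of $K$ against smooth functions are principal values.

Let $\Omega\subset\T^n$ be the set of configurations $\xi$ of $n\ge2$ distinct points. For $\gamma_1,\dots,\gamma_n\in\R$, consider
\begin{equation}\label{E1}
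\d X_t=b(X_t)\d t+\sqrt{2\nu}\,\d B_t,\qquad b_i(\xi):=\sum_{j\ne i}\gamma_jK(\xi_i-\xi_j).
\end{equation}
The generator is $\L=\nu\Delta+b\cdot\nn$, with formal adjoint $\L^*=\nu\Delta-b\cdot\nn$. For a pair $e=\{i<j\}$ write $z_e=\xi_i-\xi_j$ and $r_e=|z_e|$. Choose a smooth even function $d:\T\setminus\{0\}\to(0,1]$ equal to $|z|$ near $0$, and set
$$\Psi=\log\sum_e d(z_e)^{-3}\ge0,\qquad W=1+\sum_{e\ne e'}(r_e\vee r_{e'})^{-2-s}.$$
For $e\ne e'$, the variables $z_e,z_{e'}$ are independent and uniform under Lebesgue measure. Hence $W\in L^p(\T^n)$ for $p<4/(2+s)$. For probability densities we write
$$H(F|\bar F)=\int F\log(F/\bar F),\qquad I(F|\bar F)=\int F|\nn\log(F/\bar F)|^2,$$
and omit $\bar F$ when it equals $1$.

\begin{thm}\label{T2.1}
Let $(H)$ hold.
\begin{enumerate}
\item[$(1)$] From every point of $\Omega$, \eqref{E1} has a unique strong solution, and it stays in $\Omega$ for all times.
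\item[$(2)$] If $X_0$ has a smooth positive density $F_0$, then $X_t$ has a density $F_t\le\|F_0\|_\infty$, and
\begin{equation}\label{ENT}
H(F_t)+\nu\int_0^tI(F_{t'})\,\d t'\le H(F_0).
\end{equation}
\item[$(3)$] Let $L>0$ be a regular value of $\Psi$ and $\O=\{\Psi<L\}$. On $[t_0,t_1]\times\overline\O$, let $V\ge0$ be bounded and measurable, and let $\bar F>0$ be smooth. Start the process at time $t_0$ from a bounded sub-probability density $q^0$, kill it at rate $V$ and when it is outside $\O$, and let $q_t$ be the surviving density. Put
$$w=(q/\bar F)^3,\qquad R=\bar F^{-1}(\L^*-\pp_t)\bar F.$$
Then $w\in L^2([t_0,t_1];H_0^1(\O))$, and
\begin{align}
\frac{\d}{\d t}\int w^2\bar F&\le-\frac{10\nu}3\int|\nn w|^2\bar F+5\int(R-V)w^2\bar F,\label{LP}\\
\int q^0-\int q_t&\le\frac1L\int\Psi q^0+\int_{t_0}^t\!\int\Big(V+\frac{C_0}LW\Big)q.\label{LOSS}
\end{align}
Here $C_0$ depends only on $G,d,\nu$ and an upper bound for the $|\gamma_i|$.
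\end{enumerate}
\end{thm}

For the Biot--Savart kernel, assertion (1) goes back to \cite{Os1}. For $s<1$ and a suitable transport noise, see \cite{LS}.

\subsection{Auxiliary estimates}

The function $\Psi$ is a variant of the logarithmic functional of \cite[Chapter 4]{MP}. It essentially sees only the closest pair, which allows non-integrable kernels.

\begin{lem}\label{L2.2}
$|\L\Psi|\le C_0W$ on $\Omega$.
\end{lem}

\begin{proof}
Let $\psi_e=-3\log d(z_e)$ and $p_e=\exp(\psi_e-\Psi)$. Then $\sum_ep_e=1$, $p_e\le C(r_{e'}/r_e)^3$ for every $e'$, and
$$\L\Psi=\sum_ep_e\L\psi_e+\frac\nu2\sum_{e\ne e'}p_ep_{e'}|\nn\psi_e-\nn\psi_{e'}|^2.$$
If $r_e\le r_{e'}$, the corresponding term of the last sum is at most $C(r_e/r_{e'})^3r_e^{-2}\le Cr_{e'}^{-2}$.

Let $e=\{i,j\}$. Both $\Delta\psi_e$ and $K(z_e)\cdot(\nn\log d)(z_e)$ are bounded, since $\log|z|$ is harmonic and $K_0(z)\cdot z=0$. A third vortex $k$ contributes at most
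$$Cp_er_e^{-1}|K(\xi_i-\xi_k)-K(\xi_j-\xi_k)|.$$
Let $e'$ be the shorter of $\{i,k\}$ and $\{j,k\}$. If $r_{e'}\ge2r_e$, the mean value theorem bounds this by $Cr_{e'}^{-2-s}$. Otherwise it is at most $C(r_{e'}/r_e)^3r_e^{-1}r_{e'}^{-1-s}\le Cr_e^{-2-s}$.
\end{proof}

We also need some standard inequalities on $\T$. The last one is of the type used in \cite{BHN}. Let $\mathscr G$ be the Green function of $1-\Delta$.

\begin{lem}\label{L2.3}
\begin{enumerate}
\item[$(1)$] For $q\ge0$ and $v\in H^1(\T)$, we have $\int qv^2\le\|\mathscr G*q\|_\infty\|v\|_{H^1}^2$. If $q$ is radial and supported in $\{|z|\le1/4\}$, then
$$\mathscr G*q(x)\le C\int q(z)\log\frac1{|z|\vee|x|}\,\d z.$$
\item[$(2)$] For $p<\infty$, $\alpha\in(0,1)$ and any probability density $\rho$,
$$\|\rho\|_2^2+\|\rho\|_p+\|\rho\|_{H^{1-\alpha}}\le C_{p,\alpha}(1+I(\rho)).$$
\item[$(3)$] Let $\rho,g$ be probability densities, with $g$ smooth, $c\le g\le c^{-1}$ and $H(\rho|g)\le c^{-1}$. Then for every $\vv>0$,
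$$\|\rho-g\|_2^2\le\vv I(\rho|g)+C_{c,\vv}H(\rho|g).$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may take $q$ bounded and nonzero. With $\psi=\mathscr G*q$, integration by parts gives $\int v^2\psi^{-1}(1-\Delta)\psi\le\|v\|_{H^1}^2$, which proves the first claim. The second follows from $\mathscr G(z)\le C\log(1/|z|)$ and the formula for circle averages of the logarithm.

(2) Use $W^{1,1}\subset L^2$ for $\rho$ and $H^1\subset L^{2p}$ for $\sqrt\rho$. Moreover, $\nn\rho=2\sqrt\rho\,\nn\sqrt\rho$ gives $\|\rho\|_{W^{1,k}}\le C_k(1+I(\rho))$ for $k<2$, and $W^{1,k}\subset H^{1-\alpha}$ for $k$ close to $2$.

(3) Let $h=\rho/g$. For large $k$, the set $\{h>k\}$ has area at most $1/2$ and $\rho$-mass at most $C/\log k$. The Sobolev--Poincar\'e and Schwarz inequalities give
$$\|(h-k)^+\|_2^2\le C\|1_{\{h>k\}}\nn h\|_1^2\le\frac C{\log k}I(\rho|g).$$
It remains to note that $(h\wedge k-1)^2\le C_k(h\log h-h+1)$.
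\end{proof}

\subsection{Proof of Theorem \ref{T2.1}}

\begin{proof}[Proof of Theorem \ref{T2.1}]
(1) Since $b$ is smooth on $\Omega$, there is a unique strong solution up to $\tau_*=\lim_{\vv\downarrow0}\tau_\vv$, where $\tau_\vv=\inf\{t:\min_er_e\le\vv\}$. Smoothing $G$ inside $\{|z|<\vv\}$ gives a diffusion $X^\vv$ with smooth divergence-free drift, which agrees with $X$ up to $\tau_\vv$. If $X_0$ is uniform, so is $X_t^\vv$. It\^o's formula and Lemma \ref{L2.2} then give
$$\E\Psi(X_{t\wedge\tau_\vv})\le\|\Psi\|_1+C_0t\|W\|_1<\infty.$$
Hence $\tau_*=\infty$ a.s. for almost every starting point. We pass to every starting point as in \cite{FGP}. For $t>0$ the law of $X_t$ on $\{t<\tau_*\}$ is absolutely continuous, because that of each $X^\vv_t$ is. The Markov property gives $\P(t<\tau_*<\infty)=0$, and we let $t\downarrow0$.

(2) Both bounds are classical for $X^\vv$. By (1), $X^\vv_t\to X_t$ in total variation, and $H$ and $I$ are lower semicontinuous.

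(3) The set $\O$ is smooth and relatively compact in $\Omega$. So $q$ is the bounded weak solution of $\pp_tq=\L^*q-Vq$ with zero boundary values. With $h=q/\bar F$, integration by parts and $\div b=0$ yield
$$\frac\d{\d t}\int h^6\bar F=-30\nu\int h^4|\nn h|^2\bar F+\int(5R-6V)h^6\bar F,$$
which implies \eqref{LP}. The mass removed at rate $V$ is $\iint Vq$. To bound the mass which exits, apply It\^o's formula to $\exp(-\int_{t_0}^tV)\Psi(X_t)$ up to the exit time, at which $\Psi\ge L$. With Lemma \ref{L2.2}, this gives \eqref{LOSS}.
\end{proof}

\section{Mean-field limits for vortices of both signs}

\subsection{Framework and main result}

Let $f^0_\pm$ be smooth, strictly positive probability densities on $\T$. Start \eqref{E0} from $(f^0_+)^{\otimes N}\otimes(f^0_-)^{\otimes N}$, and let $F^N_t$ be its density at time $t$. Set
$$\mu^N=(\mu^N_+,\mu^N_-)=\Big(\frac1N\sum_i\delta_{x_i},\ \frac1N\sum_j\delta_{y_j}\Big).$$
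For $T>0$, let $\pi^N$ be the measure $\d t\,\P(\mu^N(t)\in\d\mu)$ on the compact space $[0,T]\times\mathscr P(\T)^2$.

Let $\theta$ solve \eqref{SQG} with $\theta(0)=f^0_+-f^0_-$. We define $f=(f_+,f_-)$, with $f_+-f_-=\theta$, in three ways.
\begin{itemize}
\item For $s<1$, $f$ solves \eqref{MV} with initial value $f^0$.
\item For $s=1$, $f$ has initial value $f^0$ and solves
\begin{equation}\label{CR}
\pp_tf_\pm+u\cdot\nn f_\pm=\nu\Delta f_\pm-\kappa\Lambda(f_+f_-),\qquad\kappa:=\sqrt2\,\pi.
\end{equation}
\item For $s>1$,
\begin{equation}\label{SUP}
f_\pm=\sqrt{m(t)+\theta^2/4}\pm\theta/2,
\end{equation}
where the number $m(t)>0$ is determined by $\int f_\pm=1$. Thus $f(0)=f^0$ exactly when $f_+^0f_-^0$ is constant.
\end{itemize}
By Lemma \ref{L3.2} below, $f_\pm$ are smooth positive probability densities for all times. Put $\Pi_t=f_+(t)^{\otimes N}\otimes f_-(t)^{\otimes N}$.

\begin{thm}\label{T3.1}
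Let $(H)$ hold.
\begin{enumerate}
\item[$(1)$] Suppose that $s\le1$, or that $s>1$ and $f_+^0f_-^0$ is constant. Then
\begin{equation}\label{MAIN}
\lim_{N\to\infty}\frac1NH(F^N_t|\Pi_t)=0,\qquad t\ge0.
\end{equation}
In particular, $\mu^N_\pm(t)\to f_\pm(t)$ and $\mu_+^N(t)-\mu_-^N(t)\to\theta(t)$ weakly, in probability.
\item[$(2)$] Let $s>1$, with no condition on $f^0_+f^0_-$, and let $\pi^\infty$ be a limit point of $\pi^N$. Then for $\pi^\infty$-almost every $(t,\mu)$, the measures $\mu_\pm$ have densities in $L^2(\T)$, and
\begin{equation}\label{MA}
\mu_+\mu_-\ \text{is constant on }\T.
\end{equation}
\item[$(3)$] Let $s\ge1$ and $f^0\ne(1,1)$. Then there is no $T>0$ such that $\mu^N(t)$ converges in probability to the solution of \eqref{MV} for all $t\le T$.
\end{enumerate}
\end{thm}

\paragraph{Remark 3.1.} By \eqref{SUP}, every smooth $\theta(0)$ with mean zero and $\|\theta(0)\|_1<2$ is the difference of two densities with constant product. Multiplying all intensities by a constant amounts to a change of time and viscosity, so the size restriction is only a normalization. Thus, for every $s\in(0,2)$, every smooth mean-zero solution of \eqref{SQG} is a limit of unregularized vortex systems. Note that $\kappa$ does not depend on $\nu$. We obtain no rate in \eqref{MAIN}. For $s>1$ and nonconstant $f^0_+f^0_-$ we prove (2) and (3), but do not identify the limit.

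\subsection{Proof of Theorem \ref{T3.1}}

We begin with the limit equations.

\begin{lem}\label{L3.2}
The functions $\theta$ and $f_\pm$ exist and are smooth on $[0,\infty)\times\T$, and $f_\pm>0$.
\end{lem}

\begin{proof}
Fix $a\in((s-1)^+,1)$. Since $\theta\mapsto u$ has order $s-1$, Bony's decomposition gives
$$\|u\theta\|_{C^{\alpha-a}}\le C\|\theta\|_\infty\|\theta\|_{C^\alpha},\qquad\alpha>a,$$
in H\"older--Zygmund norms. So $\div(u\theta)$ loses $1+a<2$ derivatives. Duhamel's formula gives a unique smooth solution for as long as $\|\theta\|_\infty$ is bounded, and hence for all times by the maximum principle. This settles $s<1$. It also settles $s>1$, by the implicit function theorem and $\|\theta(t)\|_1\le\|\theta(0)\|_1<2$.

For $s=1$, substitute $f_-=f_+-\theta$ in \eqref{CR}. The same argument gives a smooth solution for as long as $f_+$ is bounded. While $f_\pm>0$, at a minimum point $x_0$ of $f_+$ the nonnegative function $(f_+-f_+(x_0))f_-$ vanishes, so that $\Lambda(f_+f_-)\le f_+\Lambda f_-$ at $x_0$. The same holds with the signs exchanged, and positivity is preserved. Finally, $m=f_+f_-$ satisfies
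$$\big(\pp_t+u\cdot\nn-\nu\Delta+\kappa(f_++f_-)\Lambda\big)m=-2\nu\nn f_+\cdot\nn f_-\le\frac\nu2|\nn\theta|^2.$$
The maximum principle bounds $m$, and hence $f_\pm$, on bounded time intervals.
\end{proof}

Fix $T>0$. Constants may depend on $T,\nu,G$ and $f^0$, but never on $N$. For pairs such as $\mu$ and $f$, pairings, squared norms, entropies and Fisher informations are summed over the two signs. Theorem \ref{T2.1}(2) gives
\begin{equation}\label{AP}
F^N_t\le C^N,\qquad\int_0^TI(F^N_t)\,\d t\le CN.
\end{equation}
The next lemma contains a Krylov-type estimate and a two-species form of known semicontinuity results, cf. \cite{FHM,HM}.

\begin{lem}\label{L3.3}
For every pair $e$ of vortices and every $p>1$,
\begin{equation}\label{KR}
\E\int_0^T|\phi(z_e(t))|\,\d t\le C_p\|\phi\|_p.
\end{equation}
If $\pi^N\to\pi^\infty$ along a subsequence, then $H(\mu)\le C$ holds $\pi^\infty$-a.e., and along that subsequence
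\begin{align*}
\int I(\mu)\,\d\pi^\infty&\le\liminf\frac1N\int_0^TI(F^N_t)\,\d t,\\
\int H(\mu|f(t))\,\d\pi^\infty&\le\liminf\frac1N\int_0^TH(F_t^N|\Pi_t)\,\d t.
\end{align*}
\end{lem}

\begin{proof}
By symmetry within each species, the conditional density of one vortex given all the others has expected Fisher information at most $I(F^N_t)/N$. So \eqref{KR} follows from Lemma \ref{L2.3}(2) and \eqref{AP}.

Write $H(\mu)=\sup_ka_k(\mu)$, where $a_k(\mu)=\<\mu,\phi_k\>$ for a sequence of smooth pairs with $\int\exp\phi_{k,\pm}=1$. For fixed $n$, let $a=\max_{k\le n}a_k$. Then $\int\exp(Na(\mu^N))\,\d\xi\le n$. The entropy inequality and \eqref{AP} give
$$\E a(\mu^N)\le N^{-1}(H(F^N_t)+\log n),\qquad\P(a(\mu^N)>1+\log C)\le n\e^{-N}.$$
Let $N\to\infty$ and then $n\to\infty$. After subtracting the continuous term $\<\mu,\log f\>$, we obtain both claims on the entropy.

Similarly, $I(\mu)=\sup_ka_k(\mu)$ with $a_k(\mu)=\<\mu,-2\div v_k-|v_k|^2\>$ for smooth pairs of vector fields $v_k$. For $k\le n$ and $\beta>0$, put $c_k=\e^{\beta a_k}/\sum_{l\le n}\e^{\beta a_l}$. Let $Y$ be the vector field on $\T^{2N}$ whose component for a vortex of sign $\sigma$ at $x$ is $\sum_kc_k(\mu^N)v_{k,\sigma}(x)$. Each partial derivative of $c_k(\mu^N)$ is $O(1/N)$. By convexity of the square,
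$$I(F^N_t)\ge\E(-2\div Y-|Y|^2)\ge N\,\E\sum_{k\le n}(c_ka_k)(\mu^N)-C_{n,\beta}.$$
Integrate in time and let $N$, $\beta$ and $n$ tend to infinity in this order.
\end{proof}

We next record the algebra common to all cases. Put $m=f_+f_-$ and
$$S:=\nu\Delta f_\pm-\pp_tf_\pm-u\cdot\nn f_\pm.$$
By \eqref{SQG}, $S$ does not depend on the sign, and $\int S=0$. We have $S=0$ for $s<1$ and $S=\kappa\Lambda m$ for $s=1$. For $\sigma,\sigma'\in\{+,-\}$, define
\begin{align*}
\Phi_{\sigma\sigma'}(x,y)&=K(x-y)\cdot\big(\sigma\nn\log f_{\sigma'}(y)-\sigma'\nn\log f_\sigma(x)\big),\\
\Q_\Phi(\mu)&=\frac12\sum_{\sigma,\sigma'}\iint_{x\ne y}\Phi_{\sigma\sigma'}(x,y)\,\mu_\sigma(\d x)\mu_{\sigma'}(\d y).
\end{align*}
Since $K$ is odd, $-b\cdot\nn\log\Pi=N\Q_\Phi(\mu^N)$. Since $K$ is divergence free,
$$\sum_{\sigma'}\int\Phi_{\sigma\sigma'}(\cdot,y)f_{\sigma'}(y)\,\d y=-u\cdot\nn\log f_\sigma,\qquad\Q_\Phi(f)=0.$$
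It follows that
\begin{align}
\Q_\Phi(\mu)&=\Q_\Phi(\mu-f)-\<\mu,u\cdot\nn\log f\>,\label{CEN}\\
\Pi^{-1}(\L^*-\pp_t)\Pi&=N\<\mu^N,S/f\>+N\Q_\Phi(\mu^N-f).\label{RPI}
\end{align}

\begin{proof}[Proof of Theorem \ref{T3.1}]
The $L^2$ assertion in (2) follows from Lemmas \ref{L3.3} and \ref{L2.3}(2). The identity \eqref{MA} is proved in Subsection 3.3, independently of (1) and (3), and we use it here.

(a) {\it Proof of \eqref{MAIN} for $s\ne1$.} For $s<1$ we have $|\Phi|\le C|x-y|^{-1-s}$. For $s>1$ we have $\nn\log f_-=-\nn\log f_+$, so that $|\Phi|\le C|x-y|^{-s}$. In both cases the majorant lies in $L^p(\T)$ for some $p>1$. By \eqref{ENT}, \eqref{KR} and It\^o's formula for $\log\Pi$,
$$\frac1NH(F^N_t|\Pi_t)\le\int_0^t\Big\{-\frac\nu NI(F^N)+\E\Q_\Phi(\mu^N)-\E\<\mu^N,(\pp_t+\nu\Delta)\log f\>\Big\}.$$
Let $\mathfrak h(t)$ be the upper limit of the left side, which is bounded by \eqref{AP}. Fix $t\le T$ and take a subsequence attaining this limit, along which the measures $\pi^N$ for the interval $[0,t]$ converge to some $\pi^\infty$. By \eqref{KR}, the contribution of $|x-y|\le\vv$ to the quadratic term tends to zero with $\vv$, uniformly in $N$. So we may pass to the limit. Using Lemma \ref{L3.3}, \eqref{CEN} and
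$$I(\mu|f)=I(\mu)+\<\mu,2\Delta\log f+|\nn\log f|^2\>,$$
we obtain
\begin{equation}\label{GR}
\mathfrak h(t)\le\int\big\{-\nu I(\mu|f)+\<\mu,S/f\>+\Q_\Phi(\mu-f)\big\}\,\d\pi^\infty.
\end{equation}
Young's inequality gives $|\Q_\Phi(\mu-f)|\le C\|\mu-f\|_2^2$. If $s<1$, then $S=0$. If $s>1$, then $m$ is constant in space and $\int S=0$, so \eqref{MA} yields
\begin{align*}
\<\mu,S/f\>&=\frac1m\int S\big\{\mu_+\mu_-+m-(\mu_+-f_+)(\mu_--f_-)\big\}\\
&=-\frac1m\int S(\mu_+-f_+)(\mu_--f_-)\le C\|\mu-f\|_2^2.
\end{align*}
Since $H(\mu)\le C$, Lemma \ref{L2.3}(3) bounds the integrand of \eqref{GR} by $CH(\mu|f)$. Lemma \ref{L3.3} and Fatou's lemma now give $\mathfrak h(t)\le C\int_0^t\mathfrak h$. Hence $\mathfrak h=0$.

(b) {\it Proof of \eqref{MAIN} for $s=1$.} Since $F^N_t/\Pi_t\le C^N$, it suffices to prove that
\begin{equation}\label{STAR}
\lim_{N\to\infty}\int(F^N_t-\e^{aN}\Pi_t)^+=0\qquad\text{for every }a>0.
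\end{equation}
This holds at $t=0$. We find $t_*>0$ such that \eqref{STAR} at a time $t_0$ implies \eqref{STAR} on $[t_0,(t_0+t_*)\wedge T]$.

Let $\eta>0$ be small with $1/\eta\in\mathbb N$, and put $\delta=\e^{-\eta N}$. Constants $C$ will not depend on $\eta$, and $N$ is taken large depending on $\eta$. By Sard's theorem, $\Psi$ has a regular value $L\in[\delta^{-1/4},2\delta^{-1/4}]$. Let $\O=\{\Psi<L\}$. In Subsection 3.4 we construct $\bar F=J\Pi$ and $V$, admissible in Theorem \ref{T2.1}(3), such that for all $t\le T$ and $w\in H^1_0(\O)$,
\begin{gather}
\int J^k\Pi\le2\quad(|k|\le5),\qquad\|W\|_{L^{6/5}(\bar F)}\le CN^4,\label{D0}\\
\int(R-V)w^2\bar F\le\frac\nu3\int|\nn w|^2\bar F+C\eta N\int w^2\bar F,\label{D1}\\
\int V|w|^{1/3}\bar F\le\delta^{1/3}\Big(\int(w^2+|\nn w|^2)\bar F\Big)^{1/6}.\label{D2}
\end{gather}

Apply Theorem \ref{T2.1}(3) with $q^0=F^N_{t_0}\wedge(\delta^{-1/12}\Pi_{t_0})$. Then $q_t\le F^N_t$, and $\int q^0\to1$ by \eqref{STAR} at $t_0$. By \eqref{D0}, initially $\int w^2\bar F\le2\delta^{-1/2}$. By \eqref{LP} and \eqref{D1}, this quantity grows at most by the factor $\delta^{-5C(t-t_0)}$. Hence, for some $t_*>0$ independent of $\eta$ and $t_0$,
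$$\int w_t^2\bar F_t+\int_{t_0}^t\!\int|\nn w|^2\bar F\le C\delta^{-1},\qquad t\le(t_0+t_*)\wedge T.$$
We have $q=w^{1/3}\bar F$ and $\int\Psi\Pi\le CN^2$. So \eqref{LOSS}, \eqref{D0}, \eqref{D2} and H\"older's inequality give
$$\int q^0-\int q_t\le CN^2\delta^{\frac14-\frac1{12}}+C\delta^{\frac13-\frac16}+CN^4\delta^{\frac14-\frac16}\to0.$$
Moreover, $\int q_t^2/\Pi_t=\int w^{2/3}J\bar F\le C\delta^{-1/3}$. Therefore
$$\int(F^N_t-\e^{aN}\Pi_t)^+\le1-\int q_t+C\e^{-aN}\delta^{-1/3}.$$
Choosing $\eta\le a$ proves \eqref{STAR}.

In both (a) and (b), the convergence of $\mu^N$ follows from \eqref{MAIN} and the entropy inequality, since deviations of $\mu^N$ from $f$ have exponentially small probability under $\Pi$.

(c) {\it Proof of $(3)$.} Suppose that $\mu^N$ converges on $[0,T]$ to the solution $\bar f$ of \eqref{MV}. Then $\bar m=\bar f_+\bar f_-$ is constant in space. For $s=1$ this follows by comparing \eqref{MV} with \eqref{CR}, and for $s>1$ from \eqref{MA}. Now \eqref{MV} gives
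$$\bar m'(t)=-2\nu\nn\bar f_+\cdot\nn\bar f_-=2\nu\bar m(t)|\nn\log\bar f_+|^2.$$
The right side vanishes at a maximum point of $\bar f_+$, and so it vanishes everywhere. Thus $f^0=(1,1)$.
\end{proof}

In the next two subsections, $\zeta:[0,\infty)\to[0,1]$ is a smooth function with $\zeta=0$ on $[0,2]$ and $\zeta=1$ on $[3,\infty)$.

\subsection{Proof of \eqref{MA}}

Let $s>1$. We build a corrector for a dipole which flies along a free corridor with displacement $a$, and deduce that $\mu_+\mu_-$ is invariant under translation by $a$.

\begin{proof}[Proof of \eqref{MA}]
Fix $a\in\R^2\setminus\{0\}$, $\phi\in C^\infty(\T)$, $\beta\in C_0^\infty((0,T))$ and $k\ge1$. Fix also a smooth function $\Theta(\mu)$ of finitely many pairings of $\mu$ with smooth functions. Constants may depend on these data.

(a) {\it The corrector.} Choose $z_0\in\R^2\setminus\{0\}$ with $K_0(z_0)=a$. Let $\psi_\ell$ be a standard radial mollifier supported in $\{|z|\le\ell\}$. With $A\ge1$ to be chosen, put
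$$\vv=\frac{s-1}4,\quad r=N^{-A},\quad r'=r^{1+\vv},\quad\varphi(z)=\psi_{r'}(z-rz_0),\quad\bar\varphi(z)=\frac{1_{\{|z-rz_0|\le r'\}}}{r'^2}.$$
On the support of $\varphi$,
\begin{equation}\label{VEL}
r^{1+s}K(z)=a+O(r^\vv).
\end{equation}
Let $\Sigma\subset\T$ be the projection of the segment $[-a,a]$. Choose a smooth $c_N:\T\to[0,1]$ which vanishes within distance $N^{-3}$ of $\Sigma$, equals $1$ at distance at least $3N^{-3}$, and satisfies $|\nn^jc_N|\le C_jN^{3j}$.

Let $o$ be the configuration of all vortices except $x_1$ and $y_1$, and let $\mu^o$ be its pair of empirical measures. Define
\begin{align*}
\mathscr E(o)&=N^{-2}\sum_{j,l\ge2,\ j\ne l}d(y_j-y_l)^{-1},\\
Z(y,o)&=\prod_{e\subset o}\zeta(N^3r_e)\prod_{p\in o}c_N(p-y),\\
Q(y,o)&=\phi(y)\,\Theta(\mu^o)\,\{1-\zeta(\mathscr E(o)/k)\}\,Z(y,o),\\
U&=\varphi(x_1-y_1)\int_0^1Q(y_1+va,o)\,\d v.
\end{align*}
For large $N$, on the support of $U$ every pair other than $\{x_1,y_1\}$ has length at least $N^{-3}/2$. Thus $U\in C_0^\infty(\Omega)$. The interactions of those pairs, and the derivatives of $Q$ up to order two, are bounded by a power of $N$ which does not depend on $A$.

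The mutual interaction of $x_1$ and $y_1$ moves both with velocity $-K(x_1-y_1)/N$. It does not act on $\varphi$, and
$$a\cdot(\nn_{x_1}+\nn_{y_1})U=\varphi(x_1-y_1)\mathfrak d_1,\qquad\mathfrak d_1:=Q(y_1+a,o)-Q(y_1,o).$$
Each remaining term of $\L U$ contains at most two derivatives of $\varphi$. Since $r^{1+s}r'^{-2}=r^{2\vv}$, \eqref{VEL} gives
$$\big|Nr^{1+s}\L U+\varphi(x_1-y_1)\mathfrak d_1\big|+Nr^{1+s}|U|\le CN^cr^\vv\bar\varphi(x_1-y_1),$$
with $c$ independent of $A$. By \eqref{KR} with $p$ close to $1$, we have $\E\int_0^T\bar\varphi(x_1-y_1)\,\d t\le Cr^{-\vv/2}$. Fix $A>2c/\vv$. It\^o's formula for $\beta(t)U$ then yields
\begin{equation}\label{MIC}
\lim_{N\to\infty}\E\int_0^T\beta(t)\,\varphi(x_1-y_1)\,\mathfrak d_1\,\d t=0.
\end{equation}

(b) {\it Passage to a macroscopic scale.} Let $\mathfrak d_j$ be obtained from $\mathfrak d_1$ by exchanging $y_1$ and $y_j$. The signed measure $\lambda=\frac1N\sum_j\mathfrak d_j\delta_{y_j}$ does not depend on $x_1$. By symmetry,
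$$\E[\varphi(x_1-y_1)\mathfrak d_1]=\E[(\varphi*\lambda)(x_1)].$$
Let $\alpha=1/(4A(1+\vv))$, so that $r'^{-4\alpha}=N$ and $4\alpha<1$. The kernel of $(1-\Delta)^{-1+2\alpha}$ is positive and at most $C|z|^{-4\alpha}$. Since $|\mathfrak d_j|\le C$,
$$\|\varphi*\lambda\|^2_{H^{-1+2\alpha}}\le\frac C{N^2}\sum_{j,l}(|y_j-y_l|\vee r')^{-4\alpha}.$$
If $\lambda\ne0$, then $\mathfrak d_{j_0}\ne0$ for some $j_0$. The terms with $j=l$ or $j_0\in\{j,l\}$ contribute at most $CN^{-1}r'^{-4\alpha}=C$. The other terms contribute at most $Ck$, because of the cutoff on $\mathscr E$. So the norm is bounded in all cases, and
$$\|\varphi*\lambda-\psi_\ell*\varphi*\lambda\|_{H^{-1+\alpha}}\le C\ell^\alpha.$$
Apply Lemma \ref{L2.3}(2) to the conditional density of $x_1$ given the other vortices, and use \eqref{AP}. We find that replacing $\varphi$ by $\psi_\ell*\varphi$ in \eqref{MIC} costs at most $C\ell^\alpha$, uniformly in $N$.

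(c) {\it The limit.} For fixed $\ell$, we have $\psi_\ell*\varphi\to\psi_\ell$ uniformly. By \eqref{KR} with $p=2$, both $Z(y_1,o)$ and $Z(y_1+a,o)$ equal $1$ outside a set of $\d t\otimes\P$-measure at most $C(N^2N^{-3}+N\cdot N^{-3/2})$. Again by \eqref{KR}, the short-range part of $\mathscr E(o)$ is uniformly small in mean. So we may symmetrize over the pair $(x_1,y_1)$ and pass to the limit. With $\mathscr E(\mu)=\iint d(y-y')^{-1}\mu_-(\d y)\mu_-(\d y')$, this gives
$$\Big|\int\beta(t)\Theta(\mu)\{1-\zeta(\mathscr E(\mu)/k)\}\,\big\<(\psi_\ell*\mu_+)\mu_-,\phi(\cdot+a)-\phi\big\>\,\d\pi^\infty\Big|\le C\ell^\alpha.$$
Since $\|\mu\|_2^2\in L^1(\pi^\infty)$, dominated convergence allows us to let $\ell\to0$ and then $k\to\infty$. As $\beta$ and $\Theta$ are arbitrary,
$$\<\mu_+\mu_-,\phi(\cdot+a)-\phi\>=0\qquad\pi^\infty\text{-a.e.}$$
Taking countable dense families of $\phi$ and $a$ proves \eqref{MA}.
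\end{proof}

\subsection{Proofs of \eqref{D0}, \eqref{D1} and \eqref{D2}}

Let $s=1$, and keep the conventions of part (b) of the proof of Theorem \ref{T3.1}. All estimates are uniform in $t\le T$.

We first solve the equation for one dipole. For a pair $(x,y)$ of opposite vortices, use the coordinates $z=x-y$ and $y$. Write $(r,\vartheta)$ for the polar coordinates of $z$, and put
$$\tau=\log(\delta/r),\qquad\lambda=\frac1{2\nu N},\qquad D=\frac{z^\perp}r\cdot\nn_y.$$
The leading part of $\L^*$ for this pair is
$$2\nu\Delta_z+N^{-1}K_0(z)\cdot\nn_y=2\nu r^{-2}\mathscr A,\qquad\mathscr A:=\pp_\tau^2+\pp_\vartheta^2+\lambda D.$$
Differentiating coefficients, we have $\pp_\vartheta^2D=-D$. The operator $D_2=\frac14(D^2-\frac12\Delta_y)$ satisfies $\pp_\vartheta^2D_2=\frac12\Delta_y-D^2$. Let $D_3$ be the third-order operator in $y$, with mean-zero trigonometric coefficients, such that $\pp_\vartheta^2D_3=\frac12D\Delta_y-DD_2$. It exists because the right side is odd in $z$.

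Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Define
\begin{gather*}
P=\exp\Big(-\frac\lambda{\sqrt2}\Big(\int_{-\infty}^\tau\chi\Big)\Lambda_y\Big)m,\\
M=P+\chi(\tau)(\lambda D+\lambda^2D_2+\lambda^3D_3)P,\qquad U(z,y)=\log\frac M{m(y)}.
\end{gather*}
We have $\min m\le P\le\max m$, so $M$ is bounded above and away from zero. The function $U$ vanishes for $r\ge\delta$, and
\begin{equation}\label{UB}
|U|+|\pp_tU|+|\nn_yU|+|\nn_y^2U|\le C,\qquad|\nn_zU|+|\nn_z\nn_yU|+r|\nn_z^2U|\le\frac C{Nr}.
\end{equation}

\begin{lem}\label{L3.4}
Let $K_\delta=K+(\chi''-\chi)(\tau)K_0$ and $\rho_\delta=\chi'(\tau)/(2\pi r^2)$. Then, for some constant $c>0$,
$$2\nu(\Delta_zU+|\nn_zU|^2)+N^{-1}K_0\cdot\nn_yU=N^{-1}\Gamma(x,y)+O(g_N(z)),$$
where
\begin{align*}
\Gamma(x,y)&=(K_\delta-K)(z)\cdot\nn\log m(y)-\rho_\delta(z)\frac{S(y)}{m(y)},\\
g_N(z)&=1_{\{r\le\delta\}}\Big(\frac1{N^2\delta r}+\frac{(r/\delta)^{c/N}}{N^4r^2}\Big).
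\end{align*}
\end{lem}

\begin{proof}
The left side equals $2\nu r^{-2}(\mathscr AM/M-\lambda Dm/m)$. For $\tau\ge1$, we have $\pp_\tau^2P=-\frac12\lambda^2\Delta_yP$. By the definitions of $D_2$ and $D_3$, the terms of order $\lambda$, $\lambda^2$ and $\lambda^3$ in $\mathscr AM$ cancel. The $y$-derivatives of $P$ of positive order are $O(\e^{-c\tau/N})$, so $\mathscr AM=O(\lambda^4\e^{-c\tau/N})$. For $0\le\tau\le1$, expansion in $\lambda$ gives $M=m+O(\lambda)$ and
$$\mathscr AM=\lambda\Big\{(1-\chi+\chi'')Dm-\frac{\chi'}{\sqrt2}\Lambda m\Big\}+O(\lambda^2).$$
The claim follows, since $\chi'\Lambda m/(\sqrt2\,r^2)=\rho_\delta\kappa\Lambda m=\rho_\delta S$.
\end{proof}

The last identity, with $\int\rho_\delta=1$, is what determines $\kappa$. We now insert the corrector for isolated dipoles only:
$$\log J=\sum_{i,j}Z_{ij}\,U(x_i-y_j,y_j),\qquad Z_{ij}=\prod_{p\ne x_i,y_j}\zeta(|p-y_j|/\delta),$$
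where $p$ runs over the other vortices.

\begin{proof}[Proof of \eqref{D0}]
The pairs giving nonzero terms in $\log J$ are disjoint, and their negative vortices are $2\delta$-separated. In particular,
$$|\log J|\le C\,\#\{i:\min_j|x_i-y_j|\le\delta\}.$$
Integrating first in the $x_i$, we get $\int J^k\Pi\le(1+CN\delta^2)^N\le2$ for $|k|\le5$.

By the separation, deleting one vortex changes only boundedly many terms of $\log J$. This has two consequences:
\begin{enumerate}
\item[(i)] As a function of any one vortex, the others being fixed, $\bar F$ has $\sup\bar F\le C\inf\bar F$.
\item[(ii)] The marginal of $\bar F$ on any set of at most four vortices is bounded by $C$.
\end{enumerate}
For (ii), delete those vortices and apply the preceding moment bound to the remaining system. The bound on $W$ follows from (ii), since $3\cdot\frac65<4$.
\end{proof}

The errors involving a third vortex will be controlled by
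$$V_1=\sum_{e\ne e'}r_e^{-2}\omega_{e'},\qquad\omega_e=r_e^{-1}1_{\{r_e\le3\delta\}}.$$

\begin{lem}\label{L3.5}
There are a vector kernel $\mathbf a(x,y)$ and scalar kernels $\tilde\Phi_{\sigma\sigma'}(x,y)$ satisfying, for $r=|x-y|$ and $k=0,1$,
$$|\nn^k\mathbf a|\le C(r\vee\delta)^{-1-k},\qquad|\nn^k\tilde\Phi|\le Cr^{-1-k},$$
with the following property. If $\mathbf A(x)=\int\mathbf a(x,y)(\mu^N_--f_-)(\d y)$, then
\begin{equation}\label{RES}
R\le\sum_i\frac{\div(f_+\mathbf A)}{f_+}(x_i)+N\Q_{\tilde\Phi}(\mu^N-f)+C\sum_{i,j}g_N(x_i-y_j)+N^CV_1+1.
\end{equation}
Moreover,
\begin{equation}\label{AJ}
\sum_i|\mathbf A(x_i)|\,|\nn_{x_i}\log J|\le C\sum_{i,j}g_N(x_i-y_j)+N^CV_1.
\end{equation}
\end{lem}

\begin{proof}
We have
$$R=\Pi^{-1}(\L^*-\pp_t)\Pi+(\L^*-\pp_t)\log J+\nu|\nn\log J|^2+2\nu\nn\log\Pi\cdot\nn\log J.$$
Expand this over the pairs $e_0=\{x_i,y_j\}$. We use \eqref{UB}, $|b|\le C\sum_er_e^{-2}$ and
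$$1-Z_{ij}+\delta|\nn Z_{ij}|+\delta^2|\Delta Z_{ij}|\le N^C\sum_{e_1\ne e_0}1_{\{r_{e_1}\le3\delta\}}.$$
The following terms are bounded by $N^CV_1$.
\begin{itemize}
\item Terms containing $1-Z_{ij}$ or a derivative of $Z_{ij}$. They require two distinct pairs $e_0,e_1$ of length at most $3\delta$, and either pair absorbs a factor $\delta^{-1}$ into its $\omega$. In $Ub\cdot\nn Z_{ij}$, given the factor $r_e^{-2}$ from $b$, we use whichever of $e_0,e_1$ differs from $e$.
\item The drift exerted by a third vortex, acting on $U$. This is $O(r_e^{-2}\omega_{e_0})$ with $e\ne e_0$.
\item Products of gradients of $U$ for two different pairs, which are $O(\omega_e\omega_{e_0})$.
\item The terms $\pp_tU$, $\Delta_yU$, $\nn_z\cdot\nn_yU$, $|\nn_yU||\nn U|$, $(K-K_0)\cdot\nn_yU$ and $\nn\log\Pi\cdot\nn U$, which are $O(\omega_{e_0})$.
\end{itemize}
What remains is the expression in Lemma \ref{L3.4}. By \eqref{RPI}, up to the errors allowed in \eqref{RES}, $R$ equals
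\begin{equation}\label{R0}
N\<\mu^N,S/f\>+N\Q_\Phi(\mu^N-f)+N\iint\Gamma\,\d\mu^N_+\d\mu^N_-.
\end{equation}
The kernel $K_\delta-K$ is odd, is $O(r^{-2})$, and is supported in $\{r\le\delta\}$. The function $\rho_\delta$ is a probability density supported in the same disc. Hence
$$\int\Gamma(x,y)f_-(y)\,\d y=-\frac S{f_+}(x)+O(\delta),\qquad\int\Gamma(x,y)f_+(x)\,\d x=-\frac S{f_-}(y)+O(\delta).$$
Since $\int S=0$, the linear term in \eqref{R0} cancels, and \eqref{R0} becomes
$$N\Q_\Phi(\mu^N-f)+N\iint\Gamma\,\d(\mu^N_+-f_+)\,\d(\mu^N_--f_-)+O(N\delta).$$

The kernels $\Phi_{++}$ and $\Phi_{--}$ obey the bounds required of $\tilde\Phi$. The mixed kernel is
$$\Phi_{+-}+\Gamma=K(z)\cdot\{\nn\log f_+(x)-\nn\log f_+(y)\}+K_\delta(z)\cdot\nn\log m(y)-\rho_\delta(z)\frac Sm(y),$$
and its first term obeys them too. Write $K_\delta=-\nn^\perp G_\delta$ and $\rho_\delta=1+\div E_\delta$, where
$$G_\delta=G+\int_{r\wedge\delta}^\delta(\chi''-\chi)\big(\log(\delta/v)\big)\frac{\d v}{v^2},\qquad E_\delta=\nn\Delta^{-1}(\rho_\delta-1).$$
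The integral cancels the singularity $1/r$ of $G$. Both $G_\delta$ and $E_\delta$ are smooth and obey the bounds required of $\mathbf a$. Put
$$\mathbf a(x,y)=G_\delta(z)\nn^\perp\log m(y)-E_\delta(z)\frac Sm(y).$$
The last two terms of the mixed kernel then equal
$$f_+(x)^{-1}\div_x\big(f_+(x)\mathbf a\big)-\mathbf a\cdot\nn\log f_+(x)-\frac Sm(y).$$
Here the first term has mean zero under $f_+(x)\d x$ and gives the first sum in \eqref{RES}. The second is included in $\tilde\Phi$. The third is annihilated by $\mu^N_+-f_+$. This proves \eqref{RES}.

For \eqref{AJ}, use $|\mathbf A(x_i)|\le C+CN^{-1}\sum_l(|x_i-y_l|\vee\delta)^{-1}$. In the product with $|\nn_zU(x_i-y_j,y_j)|$, the term $l=j$ is $O(g_N(x_i-y_j))$. All other terms, including those with $\nn Z$, are bounded by $N^CV_1$ as above.
\end{proof}

The first two terms in \eqref{RES} are small for typical configurations. Put $\mathfrak l(z)=\log(1/(|z|\vee\delta))$, which is at least $\frac12\log2$ on $\T$.

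\begin{lem}\label{L3.6}
Outside a set of $f_-^{\otimes N}$-probability at most $\delta^8$, the configuration $(y_j)$ has the following properties.
\begin{enumerate}
\item[$(1)$] $\mu^N_--f_-=\alpha_1+\alpha_2+\alpha_3$, where $\|\alpha_1\|_2\le C\sqrt\eta$, $\|\alpha_2\|_1\le C\eta$, and $\alpha_3$ has total variation at most $4$ and satisfies $|\<\alpha_3,\phi\>|\le C\eta^3\|\nn\phi\|_\infty$.
\item[$(2)$] $\int|\mathbf A|^2v^2\le C\eta\|v\|^2_{H^1}$ for all $v\in H^1(\T)$.
\end{enumerate}
The analogue of $(1)$ holds for $(x_i)$ and $f_+$.
\end{lem}

\begin{proof}
(1) Let $\hat\mu$ and $\hat f$ be the densities obtained by averaging $\mu^N_-$ and $f_-$ over a grid of squares of side $\eta^3$. By the method of types, $H(\hat\mu|\hat f)\le9\eta$ outside a set of probability at most $(N+1)^{\eta^{-6}}\delta^9$. In that case $h=\sqrt{\hat\mu}-\sqrt{\smash[b]{\hat f}}$ satisfies $\|h\|_2^2\le9\eta$. Take $\alpha_1=2h\hat f^{1/2}$, $\alpha_2=h^2$ and $\alpha_3=\mu^N_--\hat\mu+\hat f-f_-$.

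(2) For fixed $x$,
$$\int\exp\big(\mathfrak l(x-y)1_{\{|x-y|\le7\eta\}}\big)f_-(y)\,\d y\le1+C\eta.$$
Apply Chernoff's bound at the $O(\delta^{-2})$ points of a $\delta$-net. Moving $x$ by at most $\delta$ changes $\mathfrak l(x-y)$ by a bounded factor. So, outside a set of probability $\delta^9$,
\begin{equation}\label{LOG1}
\sup_x\frac1N\sum_j\mathfrak l(x-y_j)1_{\{|x-y_j|\le6\eta\}}\le C\eta.
\end{equation}
Testing (1) against $\log(1/(|x-\cdot|\vee\eta))$ and using \eqref{LOG1}, we also get
\begin{equation}\label{LOG2}
\sup_x\frac1N\sum_j\mathfrak l(x-y_j)\le C.
\end{equation}

Write $\mathbf A=\mathbf A'+\mathbf A''$, where $\mathbf A'$ corresponds to the kernel $\zeta(r/\eta)\mathbf a$. This kernel has gradient $O(\eta^{-2})$ and is bounded by $C/(r\vee\eta)$, a function with norm $O(1)$ in $L^{4/3}$ and $O(\eta^{-1/2})$ in $L^4$. By (1) and Young's inequality, $\|\mathbf A'\|_4\le C\sqrt\eta$. Since $H^1\subset L^4$, this proves the bound for $\mathbf A'$.

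Let $\bar r_j=|x-y_j|\vee\delta$. Then $|\mathbf A''(x)|\le C\eta+CN^{-1}\sum_j\bar r_j^{-1}1_{\{\bar r_j\le3\eta\}}$. If $\bar r_l\ge\bar r_j$, then $2\bar r_l\ge\bar r_j\vee|y_j-y_l|$. Therefore
$$|\mathbf A''|^2\le C\eta^2+\frac CN\sum_jk_j,\qquad k_j(x):=\frac1N\sum_{l:\,|y_j-y_l|\le6\eta}\frac{1_{\{\bar r_j\le3\eta\}}}{\bar r_j(\bar r_j\vee|y_j-y_l|)}.$$
The $l$-th summand has integral at most $C\mathfrak l(y_j-y_l)$, so $\int k_j\le C\eta$ by \eqref{LOG1}. The function $k_j$ is radial about $y_j$ and constant on the disc of radius $\delta$. Lemma \ref{L2.3}(1) thus gives $\mathscr G*k_j\le C\eta\,\mathfrak l(\cdot-y_j)$. By \eqref{LOG2}, $\|\mathscr G*|\mathbf A''|^2\|_\infty\le C\eta$, and the same lemma completes the proof.
\end{proof}

Let $\mathscr B_t\subset\T^{2N}$ be the union of the exceptional sets for the two species. For a sufficiently large constant $C_1$, define
$$V=N^{C_1}\big(V_1+\delta^{-2}1_{\mathscr B_t}\big).$$

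\begin{proof}[Proof of \eqref{D1}]
Extend $w$ by zero, and write $\mathsf M=\int w^2\bar F$ and $\mathsf D=\int|\nn w|^2\bar F$. By property (i), an inequality on $\T$ can be applied in a single vortex variable under $\bar F$, at the cost of a constant factor. We estimate the terms of \eqref{RES}.

(a) We have $\int g_N\log(1/|z|)\,\d z\le C\eta/N$. By Lemma \ref{L2.3}(1),
$$\sum_{i,j}\int g_N(x_i-y_j)w^2\bar F\le C\eta(N\mathsf M+\mathsf D).$$

(b) When $(y_j)$ is exceptional, the first sum in \eqref{RES} is at most $CN\delta^{-2}$ and is absorbed by $V$. Otherwise we fix $(y_j)$ and integrate by parts in the $x_i$. The integral of this sum against $w^2\bar F$ becomes
$$-\sum_i\int\mathbf A(x_i)\cdot\big(2w\nn_{x_i}w+w^2\nn_{x_i}\log J\big)\bar F.$$
By Young's inequality and Lemma \ref{L3.6}(2), the first part contributes at most $(\nu/6+C\eta)\mathsf D+C\eta N\mathsf M$. By \eqref{AJ}, the second part is controlled by (a) and by $V$.

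(c) Write $\tilde\Phi=\Phi'+\Phi''$ with $\Phi'=\zeta(r/\eta)\tilde\Phi$. Off $\mathscr B_t$, insert the decomposition of Lemma \ref{L3.6}(1) for both species. The terms of types $(\alpha_1,\alpha_1)$, $(\alpha_1,\alpha_2)$ and $(\alpha_2,\alpha_2)$ are bounded using the $L^1$, $L^2$ and $L^\infty$ norms of $1/(r\vee\eta)$. The terms containing $\alpha_3$ are bounded using $|\nn\Phi'|\le C\eta^{-2}$. This gives
$$|\Q_{\Phi'}(\mu^N-f)|\le C\big(\eta+\eta^{3/2}|\log\eta|^{1/2}+\eta^{-1}\eta^2+\eta^{-2}\eta^3\big)\le C\eta.$$
On $\mathscr B_t$, we have $N|\Q_{\Phi'}(\mu^N-f)|\le CN/\eta$, which is absorbed by $V$. Next,
$$N|\Q_{\Phi''}(\mu^N-f)|\le C\eta N+\frac CN\sum_er_e^{-1}1_{\{r_e\le3\eta\}}.$$
Applying Lemma \ref{L2.3}(1) and Poincar\'e's inequality to $v-\int v$, we have
$$\int_{|z|\le3\eta}|z|^{-1}v^2\le C\eta\|v\|_2^2+C\eta|\log\eta|\,\|\nn v\|_2^2.$$
So $\Phi''$ contributes at most $C\eta N\mathsf M+C\eta|\log\eta|\,\mathsf D$.

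Adding (a)--(c) and taking $\eta$ small proves \eqref{D1}.
\end{proof}

\begin{proof}[Proof of \eqref{D2}]
On $\O$, every $r_e$ is at least $\e^{-L}$. Lemma \ref{L2.3}(1) and properties (i) and (ii) give, for $e\ne e'$,
$$\int r_e^{-2}w^2\bar F\le CL^2(\mathsf M+\mathsf D),\qquad\int_\O r_e^{-2}\omega_{e'}^{6/5}\bar F\le CL\delta^{4/5}.$$
By H\"older's inequality for the measure $r_e^{-2}\bar F$, and since $L\le2\delta^{-1/4}$,
$$\int V_1|w|^{1/3}\bar F\le CN^4L^{7/6}\delta^{2/3}(\mathsf M+\mathsf D)^{1/6}\le CN^4\delta^{3/8}(\mathsf M+\mathsf D)^{1/6}.$$
By \eqref{D0}, Lemma \ref{L3.6} and the Schwarz inequality, $\int_{\mathscr B_t}\bar F\le C\delta^4$. Hence
$$\delta^{-2}\int_{\mathscr B_t}|w|^{1/3}\bar F\le C\delta^{4/3}\mathsf M^{1/6}.$$
Since $\delta=\e^{-\eta N}$ and $\frac38>\frac13$, these two bounds imply \eqref{D2} for large $N$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BHN} P. Biler, W. Hebisch, T. Nadzieja, \emph{The Debye system: existence and large time behavior of solutions}, Nonlinear Anal. 23 (1994).
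\bibitem{Ch} A. J. Chorin, \emph{Numerical study of slightly viscous flow}, J. Fluid Mech. 57 (1973).
\bibitem{FW} X. Feng, Z. Wang, \emph{Quantitative propagation of chaos for 2D viscous vortex model with general circulations on the whole space}, arXiv:2411.14266.
\bibitem{FGP} F. Flandoli, M. Gubinelli, E. Priola, \emph{Full well-posedness of point vortex dynamics corresponding to stochastic 2D Euler equations}, Stochastic Process. Appl. 121 (2011).
\bibitem{FHM} N. Fournier, M. Hauray, S. Mischler, \emph{Propagation of chaos for the 2D viscous vortex model}, J. Eur. Math. Soc. 16 (2014).
\bibitem{GMPS} A. Garroni, P. van Meurs, M. A. Peletier, L. Scardia, \emph{Convergence and non-convergence of many-particle evolutions with multiple signs}, arXiv:1810.04934.
\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. 118 (1988).
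\bibitem{HR} A. Hammond, F. Rezakhanlou, \emph{The kinetic limit of a system of coagulating planar Brownian particles}, arXiv:math/0507522.
\bibitem{HM} M. Hauray, S. Mischler, \emph{On Kac's chaos and related problems}, J. Funct. Anal. 266 (2014).
\bibitem{JW} P.-E. Jabin, Z. Wang, \emph{Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels}, Invent. Math. 214 (2018).
\bibitem{LY} E. H. Lieb, J. Yngvason, \emph{The ground state energy of a dilute two-dimensional Bose gas}, J. Stat. Phys. 103 (2001).
\bibitem{LS} D. Luo, M. Saal, \emph{Regularization by noise for the point vortex model of mSQG equations}, arXiv:1906.10191.
\bibitem{MP} C. Marchioro, M. Pulvirenti, \emph{Mathematical Theory of Incompressible Nonviscous Fluids}, Springer, 1994.
\bibitem{NRS} Q. H. Nguyen, M. Rosenzweig, S. Serfaty, \emph{Mean-field limits of Riesz-type singular flows}, arXiv:2107.02592.
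\bibitem{NS} Q. H. Nguyen, S. Serfaty, \emph{Singular mean-field limits via a multiscale mollification metric}, arXiv:2607.10686.
\bibitem{Os1} H. Osada, \emph{A stochastic differential equation arising from the vortex problem}, Proc. Japan Acad. Ser. A 61 (1985).
\bibitem{Os2} H. Osada, \emph{Propagation of chaos for the two dimensional Navier--Stokes equation}, Proc. Japan Acad. Ser. A 62 (1986).
\bibitem{Se} S. Serfaty, \emph{Mean field limit for Coulomb-type flows}, Duke Math. J. 169 (2020).
\bibitem{WZZ} Z. Wang, X. Zhao, R. Zhu, \emph{Mean-field limit of non-exchangeable interacting diffusions with singular kernels}, arXiv:2209.14002.
\bibitem{Wy} D. Wynter, \emph{Quantitative propagation of chaos for the mixed-sign viscous vortex model on the torus}, arXiv:2106.05255.
\bibitem{Ya} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991).
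\bibitem{Zv} A. K. Zvonkin, \emph{A transformation of the phase space of a diffusion process that removes the drift}, Mat. Sb. 93 (1974).
\end{thebibliography}

\end{document}
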